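\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Cir}{\mathrm{Cir}}
\newcommand{\Low}{\mathrm{Low}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}

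\title{The scaling limit of the two dimensional forest fire process\\
with non instantaneous propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the sites of $\zz^2$, trees grow at rate $1$, are struck by lightning at rate
$\la$, and pass the fire to their neighbors at rate $\pi$. We let $\pi\to\infty$ with
$\la\pi^2\to\kappa\in(0,\infty)$, so that growth, ignition and propagation act on the
same scales, and we prove that the process has a scaling limit for all times. In the
limit every point burns infinitely often. Between two fires the forest is a
self-destructive percolation, iterated as many times as the point has burnt, and each
fire front moves at a speed given by first passage percolation in the forest left by
its predecessors.
\end{abstract}

\tableofcontents

\section{Introduction}
We define the model, review what is known about it, and describe the content of the
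paper.

\subsection{The discrete model}
\begin{defin}\label{ffp}
Let $\la>0$ and $\pi\geq1$. Attach to each $x\in\zz^2$ independent Poisson processes
$N^S(x)$, $N^M(x)$, $N^P(x)$ with rates $1$, $\la$, $\pi$. The $(\la,\pi)$-forest fire
process, or $(\la,\pi)$-FFP, is the $\{0,1,2\}$-valued process
$(\eta^{\la,\pi}_t(x))_{t\geq0,x\in\zz^2}$ which starts from $0$ everywhere and evolves
as follows.
\begin{itemize}
\item When $N^S(x)$ jumps, a \emph{seed} falls: if $x$ is vacant (state $0$), it becomes
occupied by a tree (state $1$).
\item When $N^M(x)$ jumps, a \emph{match} falls: if $x$ is occupied, it starts burning
(state $2$).
\item When $N^P(x)$ jumps and $x$ is burning, $x$ becomes vacant and its occupied
nearest neighbors start burning.
\end{itemize}
\end{defin}
The interaction has finite range, so the usual graphical construction applies. On
$\zz$, this is the process studied by Le Cousin \cite{lc}.

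\subsection{Motivation and references}
Forest fire models were proposed by Bak, Chen and Tang \cite{bct} and by Drossel and
Schwabl \cite{ds} as examples of self-organized criticality. The basic question is what
the forest looks like, after many fires, when lightning is rare and fire is fast.

\subsubsection*{Forest fire on $\zz$}
For instantaneous propagation, van den Berg and J\'arai \cite{bj} found the order of the
density of vacant sites, and Bressaud and Fournier \cite{bf,bf2} obtained the scaling
limit. Le Cousin \cite{lc} treated finite $\pi$ and found three regimes. In the
intermediate one, fires cross the rescaled space at a finite speed. All these works use
the fact that on $\zz$ one vacant site stops a fire, and that a fire erases the past of
the zone it crosses. Both facts fail in the plane.

\subsubsection*{Forest fire on $\zz^2$}
Cox and Durrett \cite{cd} proved a shape theorem for a single fire without regrowth.
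Durrett and Neuhauser \cite{dn} showed that with regrowth a fire can last forever.
Simulations by Grassberger and Kantz \cite{gk} of the model without lightning indicated
that, when growth is slow, the large scale evolution is deterministic rather than
critical.

To describe the forest after one large fire, van den Berg and Brouwer \cite{bb,bb2}
introduced self-destructive percolation: remove the infinite cluster of a Bernoulli
percolation, then let trees grow again. It was studied further in \cite{bbv} and by
Kiss, Manolescu and Sidoravicius \cite{kms}, and Graf \cite{graf} obtained it as a limit
of forest fires on trees. For instantaneous propagation in the plane, van den Berg and
Nolin analyzed a model without regrowth \cite{bn}, and a model with regrowth, in which
clusters burn on reaching a given size, up to a short time after the percolation time
\cite{bn2}. We know of no earlier scaling limit for a planar forest fire with regrowth
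that is valid for all times.

\subsubsection*{Main idea of the present paper}
We prove such a limit in the planar analogue of the intermediate regime of \cite{lc}. A
planar fire burns the infinite cluster and spares the finite ones. The forest near a
point therefore remembers all its burning times, and is an \emph{iterated}
self-destructive percolation. This model is not monotone in the burning times, has
infinite range, and no FKG inequality is available for it. We show that it nevertheless
has a sharp phase transition, that the critical time is a Lipschitz function of the
past, and that the speed of fire vanishes at the critical time. Together these facts
keep each front away from the critical zone left behind by the previous one, and this
allows an induction over the successive fires.

Several ideas come from earlier work. Proving sharp thresholds first and gluing
crossings afterwards, so as to avoid FKG, is the strategy of Muirhead, Rivera and
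Vanneuville \cite{mrv}. The multi-scale comparison of pivotal probabilities is inspired
by \cite{dgrs}, and the counting of oscillations by Bollob\'as and Riordan \cite{br}.
The vanishing of the speed adapts the tortuosity argument of Aizenman and Burchard
\cite{ab}, and the bypassing of defects is in the spirit of \cite{gmpt}. Describing a
forest through ages was done in mean field in \cite{cry}. The overall scheme of
localization and coupling is that of \cite{bf,lc}.

We do not treat instantaneous propagation, the stationary regime, or dimensions
$d\geq3$.

\subsection{Plan of the paper}
Section \ref{main} defines the limit process and states the results. Section
\ref{sharp} studies percolation in a dependent environment. Section \ref{propa} applies
this to iterated self-destructive percolation and contains the propagation lemmas. The
limit process is built in Section \ref{limit}. Section \ref{loc} reduces the problem to
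finitely many matches, and Section \ref{conv} proves the convergence.

\section{Main results}\label{main}
\subsection{Notation}
We write $|x|$ for the sup norm and $\|x\|$ for the Euclidean norm. We set
$B_r(x)=\{y\in\zz^2:|y-x|\leq r\}$, $\partial B_r(x)=\{y\in\zz^2:|y-x|=r\}$ and
$B_r=B_r(0)$. Two sites are $*$-neighbors if $|x-y|=1$.

A \emph{forest} is a configuration of occupied (\emph{open}) and vacant (\emph{closed})
sites. Open paths use nearest neighbor steps and closed paths use $*$-steps. We call
open and closed the two \emph{colors}. Paths of a given color \emph{decay
exponentially} if the probability that one of them joins $0$ to $\partial B_r$ is at
most $Ce^{-cr}$. Positive constants $c,C$ may change from line to line, and integer
parts are omitted where they play no role. All our norms $\nu$ have the symmetries of
$\zz^2$, so that $|v|\nu(e_1)\leq\nu(v)\leq2|v|\nu(e_1)$.

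\subsection{Heuristic scales and relevant quantities}
\subsubsection*{Time and space scales}
A burnt zone needs a time of order $1$ to percolate again, so we do not rescale time.
In that time a fire travels a distance of order $\pi$, so we divide space by $\pi$.
Matches then fall with intensity $\la\pi^2$. For $\kappa\in(0,\infty)$, we call
\emph{regime $\cR(\kappa)$} the limit $\pi\to\infty$, $\la\pi^2\to\kappa$.

\subsubsection*{The local forest}
Let $\Xi$ be a Poisson process of seeds on $\zz^2\times(0,\infty)$, of rate $1$ at each
site, in which every seed carries an independent exponential mark of mean $1$. Let
$\bt=(t_1,\dots,t_k)$ with $0=t_0<t_1<\dots<t_k\leq t$. Start from the empty forest, let
the seeds occupy vacant sites, and remove all infinite clusters at each of the times
$t_1,\dots,t_k$. We denote the forest obtained at time $t$ by
$\omega_{\bt,t}=\omega_{\bt,t}(\Xi)$. The case $k=1$ is self-destructive percolation.

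The tree at $x$ keeps the mark $w(x)$ of its seed. The \emph{weight} of an open path is
the sum of the marks of its sites, the last site excluded.

\begin{theo}\label{static}
Put $\cH_0=\{\emptyset\}$. For every $k\geq0$ there is a locally Lipschitz function
$t_c$ on $\cH_k$, with $t_k<t_c(\bt)<\infty$, such that the following holds with
$\cH_{k+1}=\{(\bt,t):\bt\in\cH_k,\ t>t_c(\bt)\}$.
\begin{enumerate}
\item If $t_k<t<t_c(\bt)$, open paths of $\omega_{\bt,t}$ decay exponentially. If
$t>t_c(\bt)$, closed paths decay exponentially, locally uniformly in $(\bt,t)$, and
there is a unique infinite cluster.
\item For $(\bt,t)\in\cH_{k+1}$ there is a norm $\mu_{\bt,t}\geq\|\cdot\|/20$ such that
the least weight of an open path between two sites $a,a'\in B_n$ of the infinite cluster
is $\mu_{\bt,t}(a'-a)+o(n)$, uniformly in $a,a'$, in probability.
\item The norm $\mu_{\bt,t}$ is continuous on $\cH_{k+1}$ and non increasing in $t$. For
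$\bt'\in\cH_k$, $\mu_{\bt,t}(e_1)\to\infty$ as $(\bt,t)\to(\bt',t_c(\bt'))$.
\end{enumerate}
\end{theo}

\subsection{Definition of the limit forest fire process}
Consider a Poisson process of matches $(y,s)$ on $\rr^2\times(0,\infty)$ with intensity
$\kappa\,dy\,ds$. Each match carries its own independent copy $\Xi^y$ of $\Xi$.

\begin{defin}\label{lffp}
The limit forest fire process, or LFFP$(\kappa)$, is the sequence of functions
$T_k:\rr^2\to[0,\infty]$ defined by $T_0=0$ and the following recursion. Given
$\bT_k=(T_1,\dots,T_k):\rr^2\to\cH_k$, set
\[S_k(x)=t_c(\bT_k(x)),\qquad F_k(x,t,v)=\mu_{\bT_k(x),t}(v)\quad\text{for }t>S_k(x).\]
A match $(y,s)$ is a \emph{source} for $T_{k+1}$ if $s>S_k(y)$ and the origin belongs to
the infinite cluster of $\omega_{\bT_k(y),s}(\Xi^y)$. A Lipschitz path
$\gamma:[s,t]\to\rr^2$ is \emph{admissible} if $u>S_k(\gamma(u))$ for all $u$ and
$F_k(\gamma(u),u,\gamma'(u))\leq1$ for almost all $u$. Then
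\[T_{k+1}(x)=\inf\{t:\ \gamma(s)=y\text{ and }\gamma(t)=x\text{ for some source }(y,s)
\text{ and some admissible }\gamma\}.\]
\end{defin}
The \emph{history} of $(x,t)$ is $\bT(x,t)=\bT_k(x)$, where $T_k(x)<t\leq T_{k+1}(x)$. A
match $(y,s)$ \emph{hits a tree} if the origin is open in
$\omega_{\bT(y,s),s}(\Xi^y)$. The \emph{burning set} $\cF$ is the union of the graphs of
the $T_k$, $k\geq1$, and of the matches that hit a tree.

\subsection{Formal dynamics}
{\it 1. Growth.} The $k$-th fire passes at $x$ at time $T_k(x)$. The forest around $x$
is then subcritical until time $S_k(x)$, and supercritical afterwards.

{\it 2. Microscopic fires.} A match that hits a finite cluster burns it and has no
macroscopic effect. Unlike in dimension one, it creates no barrier.

{\it 3. Macroscopic fires.} A match that hits the infinite cluster starts a front. The
velocities available to this front form the unit ball of $F_k(x,t,\cdot)$. Two fronts
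that meet extinguish each other. A front that comes close to the previous one slows
down.

\subsection{Well posedness}
\begin{theo}\label{wp}
Almost surely the recursion of Definition \ref{lffp} is well defined for all $k$. Each
$T_k$ is finite and locally Lipschitz, $T_k<S_k<T_{k+1}$, and $T_k\to\infty$ locally
uniformly. The function $T_k(x)\wedge t$ is determined by the finitely many matches in
the cone $\{(y,s):\|y-x\|\leq20(t-s)\}$. For fixed $x$, $t$ and $k\geq1$,
$\pp[T_k(x)=t]=0$.
\end{theo}

\subsection{The convergence result}
Let $\cF^{\la,\pi}=\{(x/\pi,t):\eta^{\la,\pi}_t(x)=2\}$.

\begin{theo}\label{converge}
Fix a compact set $K\subset\rr^2\times[0,\infty)$, distinct points
$x_1,\dots,x_q\in\rr^2$ and times $t_1,\dots,t_q>0$. Let $\Xi^{x_1},\dots,\Xi^{x_q}$ be
independent copies of $\Xi$, independent of the LFFP$(\kappa)$. The $(\la,\pi)$-FFP can
be coupled with these objects so that, for all $\e>0$ and $r\geq1$, the following holds
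with probability tending to $1$ in the regime $\cR(\kappa)$.
\begin{enumerate}
\item Every point of $\cF^{\la,\pi}\cap K$ is within distance $\e$ of $\cF$, and every
point of $\cF\cap K$ is within distance $\e$ of $\cF^{\la,\pi}$.
\item For each $j$, $\eta^{\la,\pi}_{t_j}(\lfloor\pi x_j\rfloor+\cdot)$ coincides on
$B_r$ with $\omega_{\bT(x_j,t_j),t_j}(\Xi^{x_j})$.
\end{enumerate}
\end{theo}

\subsection{Cluster size distribution}
Let $\Delta^{\la,\pi}_t$ be the diameter of the occupied cluster of the origin in
$\eta_t^{\la,\pi}$. Let $\Delta_t\in[0,\infty]$ be the same quantity for
$\omega_{\bT(0,t),t}(\Xi)$, where $\Xi$ is independent of the LFFP$(\kappa)$. The empty
cluster has diameter $0$.

\begin{cor}\label{cor}
For all $t>0$ outside a countable set, a.s. $t\neq t_c(\bT(0,t))$. For such $t$, in the
regime $\cR(\kappa)$, $\pp[\Delta^{\la,\pi}_t=n]\to\pp[\Delta_t=n]$ for every integer
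$n$, and
\[\lim_{M\to\infty}\limsup_{\la,\pi}\ \pp\big[M\leq\Delta^{\la,\pi}_t\leq\pi/M\big]=0.\]
\end{cor}
Thus, however many fires have occurred, the forest at a typical time is not critical:
a typical cluster is either bounded or macroscopic. In dimension one, on the contrary,
all the intermediate powers of $1/\la$ occur with positive probability \cite{bf,lc}.

\section{Percolation in a quasi-local environment}\label{sharp}
This section proves the sharpness result behind Theorem \ref{static}-1.

\subsection{The setting}
Let $\cH\subset\rr^k$ be open. The parameter is $p=(\bt,u)\in\cH\times(0,\infty)$. Let
$(\xi_x)_{x\in\zz^2}$ be i.i.d. on a finite set, with weights that are positive and
$C^1$ in $\bt$. The \emph{environment} $\ell\in\{0,\dots,k\}^{\zz^2}$ is a function of
$\xi$ which does not depend on $p$ and commutes with the symmetries of $\zz^2$. We
assume that for each $N\geq1$ there is another such function $\ell^N$, with $\ell^N_x$
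determined by $\xi$ in $B_N(x)$, and that locally uniformly in $\bt$
\begin{equation}\label{ql}
\pp[\ell_0\neq\ell^N_0]\leq Ce^{-cN}.
\end{equation}
Let $U_x(i)$, for $x\in\zz^2$ and $0\leq i\leq k$, be independent Bernoulli variables,
independent of $\xi$. Their parameters $q_i(p)\in(0,1)$ are $C^1$, with
$\partial_uq_i>0$. We study the forest $\sigma_x=U_x(\ell_x)$ and its approximations
$\sigma^N_x=U_x(\ell^N_x)$. We write $\pp_\ell$ for the law given the environment. It is
a product measure.

We call $p$ \emph{subcritical} if open paths decay exponentially, \emph{supercritical}
if closed paths do, and \emph{critical} otherwise.

\begin{theo}\label{abstract}
Assume that for each $\bt$ some $(\bt,u)$ is subcritical and some $(\bt,u)$ is
supercritical. Then there is a locally Lipschitz function $u_c$ such that $(\bt,u)$ is
subcritical if $u<u_c(\bt)$ and supercritical if $u>u_c(\bt)$.
\end{theo}

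We use two published results.

\medskip\noindent\emph{Shape theorem} (Bj\"orklund \cite[Theorem 1.2]{bjo}). Let $d$ be
a stationary ergodic random semimetric on $\zz^2$ with $\E[d(0,e_i)^3]<\infty$ for
$i=1,2$. Then there is a seminorm $m$ such that a.s. $d(0,x)=m(x)+o(|x|)$. Applying
this from the points of a fine grid and using the triangle inequality, we get
$\max_{x,y\in B_n}|d(x,y)-m(y-x)|=o(n)$ in probability.

\medskip\noindent\emph{Junta theorem} (Friedgut \cite{fr}; see \cite[Section 10.3]{od}
for finite alphabets). Consider i.i.d. variables each of whose values has probability
at least $p_0$. Let $\Inf_x(A)$ be the probability that resampling the variable of
index $x$ changes $1_A$. If $\sum_x\Inf_x(A)\leq I$, then $\pp[A\triangle A']\leq\e$ for
some event $A'$ depending on at most $K(p_0,I,\e)$ variables. This extends to countably
many variables, by freezing all but finitely many of them at a typical value. We apply
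it to the variables $(\xi_x,U_x)$.

\subsection{A finite size criterion}
\begin{lem}\label{fsc}
There are an absolute constant $\e_0>0$ and an integer $n_0$, depending only on the
constants in \eqref{ql}, with the following property. Suppose that for some $n\geq n_0$
the probability that a path of a given color joins $B_n$ to $\partial B_{10n}$ is less
than $\e_0$. Then paths of this color decay exponentially, uniformly in a neighborhood
of $p$.
\end{lem}

\begin{proof}
Let $N_j=2^jn$ and $z\in N_j\zz^2$. Call $(z,0)$ bad if in $\sigma^n$ a path of the
given color joins $B_n(z)$ to $\partial B_{10n}(z)$. For $j\geq1$, call $(z,j)$ bad if
$\ell^{N_{j-1}}\neq\ell^{N_j}$ somewhere in $B_{10N_j}(z)$. Badness of $(z,j)$ depends
on the variables in $B_{11N_j}(z)$. If $n_0$ is large, it has probability at most
$(2\e_0)^{2^j}$, and this remains true near $p$.

Take a path of the given color from $0$ to $\partial B_r$, with $r>40n$. Each of its
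sites $x$ lies in $B_{N_j}(z)$ for some bad $(z,j)$. Indeed, if this fails for all
$j\geq1$, then $\ell^n=\ell$ on $B_{18n}(x)$, and the path makes the nearest $(z,0)$
bad. By Vitali's covering lemma we can select disjoint boxes $B_{11N_j}(z)$, with
$(z,j)$ bad, whose triples cover the path. Among them there is a sequence of distinct
$(z_i,j_i)$, $i\leq m$, such that the first triple contains $0$, consecutive triples
meet or touch, and $67n\sum_i2^{j_i}\geq r$. Given the $j_i$, there are at most
$\prod_iC4^{j_i}$ choices for the $z_i$. By independence, the probability of such a
path is at most
\[e^{-r/(67n)}\sum_{m\geq1}\Big(\sum_{j\geq0}C4^j(2e\e_0)^{2^j}\Big)^m,\]
and the sum is at most $1$ if $\e_0$ is small.
\end{proof}

Hence the subcritical parameters and the supercritical parameters form two open sets.
They are disjoint, since a square has either an open vertical crossing or a closed
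horizontal one. At a critical parameter, for both colors and all $n\geq n_0$,
\begin{equation}\label{arm}
\pp[\text{a path of that color joins }B_n\text{ to }\partial B_{10n}]\geq\e_0.
\end{equation}

\subsection{Comparison of influences}
We first show that near a critical parameter, connections of both colors are cheap. A
number is \emph{dyadic} if it is an integer power of $2$. In this section, rectangles
have their sides parallel to the axes.

\begin{lem}\label{ring}
Let $p$ be critical. There are $c_1,C_1>0$ such that, for every dyadic
$\beta\leq1/8$, the following holds in a neighborhood of $p$ for all large dyadic $r$.
Let $D$ be a rectangle with sides longer than $10r$ which meets $B_r(x)$. With
probability at least $1-e^{-c_1\beta r}$, the environment $\ell^{4\beta r}$ satisfies:

\smallskip\noindent$(G_r)$ there is $s\in[2r,3r]$ such that, for each color, any two
sites of $\partial B_s(x)\cap D$ are joined in $B_s(x)\cap D$ by a path of that color
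with conditional probability at least $e^{-C_1\beta^2r}$.
\end{lem}

\begin{proof}
\step{1} Fix a color and put $d(y,y')=-\log\pp_\ell[y\leftrightarrow y']$ for
$y\neq y'$. By Harris' inequality $d$ is a semimetric, and $d(y,y')\leq C|y-y'|$. Let
$m$ be its seminorm. If $m(e_1)>0$, then $m$ is a norm by symmetry, and the shape
theorem with a union bound contradicts \eqref{arm}. So $\E[d(0,Le_1)]=o(L)$.

We can therefore choose $L$, and then $L'\geq L$, such that
\[g(y)=\frac1L\sum_{\text{colors}}\ \sum_{i=1,2}
-\log\pp_\ell[y\leftrightarrow y+Le_i\text{ in }B_{L'}(y)]\]
has mean less than $\beta^2$. Note that $0\leq g\leq C$, with $C$ independent of $\beta$.
Let $g^N$ be the same quantity computed with $\ell^N$. Fix a large dyadic
$N_0\geq L'\vee\beta^{-2}$ with $\E[g^{N_0}(0)]<2\beta^2$. This inequality persists near
$p$.

\step{2} We claim that with probability at least $1-e^{-c_1\beta r}$,
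\begin{equation}\label{area}
\sum_{y\in B_{3r}(x)}g^{4\beta r}(y)\leq C\beta^2r^2.
\end{equation}
The field $g^{N_0}$ is bounded and finitely dependent. By Hoeffding's inequality it
satisfies this bound, except with probability exponentially small in $r^2$.

For dyadic $N$ with $N_0\leq N<4\beta r$, cover $B_{3r}(x)$ by $M$ squares of side $N$,
where $(r/N)^2\leq M\leq C(r/N)^2$. Call a square bad if $g^N\neq g^{2N}$ somewhere in
it. This has probability at most $e^{-cN}$, and the squares split into a bounded number
of classes of independent ones. Put $\delta_N=1/N+\beta N/r$. By Chernoff's bound, a
class contains more than $\delta_NM$ bad squares with probability at most
\[(eNe^{-cN})^{\delta_NM}\leq e^{-cN\delta_NM/2}\leq e^{-c\beta r/2}.\]
If this happens for no class and no $N$, then $g^{N_0}$ and $g^{4\beta r}$ differ at no
more than $Cr^2\sum_N\delta_N\leq C\beta^2r^2$ sites of $B_{3r}(x)$. The claim follows.

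\step{3} By \eqref{area} there is $s\in[2r,3r]$ such that the sum of $g^{4\beta r}$ over
$\partial B_{s-L'}(x)$ is at most $C\beta^2r$. The set of $y\in\partial B_{s-L'}(x)$
with $B_{L'}(y)\subset D$ is connected and consists of at most four segments. It comes
within distance $L'$ of every site of $\partial B_s(x)\cap D$. Follow each segment by
steps of length $L$, using the residue class modulo $L$ on which the sum of
$g^{4\beta r}$ is smallest, and prescribe the color of the $O(L')$ remaining sites. By
Harris' inequality this has conditional probability at least $\exp(-C\beta^2r-CL')$.
\end{proof}

Let $D$ be a rectangle of height at least $n$ and diameter at most $n^2$. Let $I_0$ and
$I_1$ be intervals of length at least $n$ of its bottom and top rows. We call
\emph{$n$-crossing event} the event $A$ that an open path in $D$ joins $I_0$ to $I_1$.
By planar duality \cite[Chapter 2]{ke}, $A^c$ is the event that a closed path in $D$
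joins the two other arcs of the boundary of $D$, endpoints included. A set of sites is
\emph{pivotal} if $A$ holds when it is made open and fails when it is made closed.

We have the Russo type inequalities, locally uniformly in $p$,
\begin{equation}\label{russo}
\partial_u\pp[A]\geq c\sum_y\pp[y\text{ is pivotal}],\qquad
\|\nabla_\bt\pp[A]\|\leq C\sum_x\Inf_x(A).
\end{equation}
The first is Russo's formula given $\ell$. The second is standard for events depending
on finitely many variables. It extends to $A$ because, by \eqref{ql}, the corresponding
event for $\sigma^N$ depends on $O(N^2)$ variables and differs from $A$ with
probability exponentially small in $N$.

\begin{prop}\label{infl}
Each critical parameter has a neighborhood in which, for all $n$ and all $n$-crossing
events $A$,
\[\sum_x\Inf_x(A)\leq C\,\partial_u\pp[A]+Ce^{-cn}.\]
\end{prop}

\begin{proof}
Fix $x$ and center all boxes at $x$. The dyadic numbers $\beta$ (small) and $r_0$
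(large) are chosen below, and $r,r'$ range over dyadic numbers at least $r_0$.

\step{1} We let the range of dependence grow with the distance to $x$. Put
$\ell^{[r]}_y=\ell_y^{\beta\varrho}$, where $\varrho$ is the least dyadic number at
least $r\vee|y-x|$. Let $\sigma^{[r]}$ be the corresponding forest. Outside $B_r$, it
coincides with $\sigma^{[r_0]}$ and with $\sigma^{[2r]}$. Let $\Piv_r$ be the event that
$B_r$ is pivotal in $\sigma^{[r_0]}$, and let $h_r=\pp[\Piv_r]$. The events $\Piv_r$
increase with $r$, and $\Piv_r$ depends only on the variables outside $B_{r/2}$.

The event $E_r=\{\ell^{[r]}\neq\ell^{[2r]}\}$ depends only on the variables in $B_{2r}$.
After decreasing $c_1$, we have $\pp[E_r]\leq e^{-c_1\beta r}$. If $A$ holds for exactly
one of $\sigma^{[r]}$ and $\sigma^{[2r]}$, then $E_r\cap\Piv_{4r}$ occurs, and these two
events are independent. Moreover $\sigma^{[r]}\to\sigma$ a.s., and the variables at $x$
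affect $\sigma^{[r_0]}$ only in $B_{r_0}$. Put $a=c_1\beta/8$ and
$Z=\sum_re^{-ar}h_r<\infty$. We get
\begin{equation}\label{infZ}
\Inf_x(A)\leq h_{r_0}+2\sum_re^{-c_1\beta r}h_{4r}\leq(e^{ar_0}+2)Z.
\end{equation}

\step{2} Let $r\leq n/100$ and assume that $B_r$ meets $D$; otherwise $h_r=0$. Suppose
that $\Piv_r$ and $G_r$ occur, and that no $E_{r'}$ with $r'\geq4r$ occurs. Then
$\ell=\ell^{[4r]}$, which equals $\ell^{4\beta r}$ on $B_{4r}$. Let $s$ be the smallest
radius given by $G_r$. Since $s\geq2r$, the box $B_s$ is pivotal in $\sigma$.

Condition on $\xi$ and on $U$ outside $B_s$, and let $f$ be the conditional probability
of $A$. When $B_s$ is made open, a crossing exists and meets $B_s$. Consider its first
and last sites in $B_s$. If one of them is not in $\partial B_s$, it belongs to $I_0$ or
$I_1$, and we replace it by a site of the same interval in $\partial B_s$. This gives
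two sites of $\partial B_s\cap D$ whose connection in $B_s\cap D$ implies $A$. Hence
$f\geq e^{-C_1\beta^2r}$. The same argument for closed paths gives
$1-f\geq e^{-C_1\beta^2r}$. By the Efron--Stein inequality, $f(1-f)$ is at most the
conditional mean number of pivotal sites in $B_s$.

The event $G_r$ depends on the variables in $B_{4r}$, so it is independent of
$\Piv_{8r}$. Writing $\Pi_r=\sum_{y\in B_{3r}}\pp[y\text{ is pivotal}]$, we obtain
\[h_r\leq e^{2C_1\beta^2r}\Pi_r+e^{-c_1\beta r}h_{8r}
+\sum_{r'\geq4r}e^{-c_1\beta r'}h_{4r'}\leq e^{2C_1\beta^2r}\Pi_r+2Z.\]

\step{3} Choose $\beta$ with $2C_1\beta^2\leq a/2$, and then $r_0$ so large that
$\sum_re^{-ar}\leq1/4$. Summing the last inequality against $e^{-ar}$ gives
\[Z\leq2\sum_re^{-ar/2}\Pi_r+2\sum_{r>n/100}e^{-ar}1_{\{B_r\cap D\neq\emptyset\}}.\]
Insert this in \eqref{infZ}, sum over $x$, and use \eqref{russo}.
\end{proof}

\subsection{Proof of Theorem \ref{abstract}}
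Fix $\bt$. By monotonicity in $u$ and by Lemma \ref{fsc}, the critical values of $u$
form a nonempty compact interval. Suppose that it contains $[u,u']$ with $u<u'$. We may
assume that Proposition \ref{infl} applies on all of $[u,u']$. Steps 1 to 4 derive a
contradiction.

\step{1} Let $A_n$ be $n$-crossing events with $\pp_u[A_n]\geq c>0$ along a sequence.
Let $A_n^+$ be the union of the horizontal translates of $A_n$ by at most $\sqrt n$. We
claim that $\pp_{u'}[A_n^+]\to1$.

For some $u_n\in[u,u']$ we have $\partial_u\pp[A_n]\leq1/(u'-u)$, so the sum of the
influences at $u_n$ is bounded. By the junta theorem, $A_n$ is $\e$-close to an event
depending on a set $J$ of at most $K=K(\e)$ sites. For any $M$, there are $M$ pairwise
disjoint horizontal translates of $J$ by at most $MK^2$. So for $n$ large,
\[\pp_{u'}[A_n^+]\geq\pp_{u_n}[A_n^+]\geq1-(1-c+\e)^M-M\e.\]
Let $\e\to0$ and then $M\to\infty$.

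\step{2} We claim that under $\pp_u$ the following events have probability tending to
$0$:
\begin{itemize}
\item[(A)] for fixed $0<h'<h$, an open vertical crossing of $[0,h'n]\times[0,hn]$;
\item[(B)] for fixed $h>0$ and $0<b<K$, an open path in $[-Kn,Kn]\times[0,hn]$ from
$[-Kn,0]\times\{0\}$ to $[bn,Kn]\times\{hn\}$.
\end{itemize}
Otherwise, by Step 1, an event of the same form with slightly different $h'$, $b$, $K$
has $\pp_{u'}$-probability tending to $1$ along a subsequence. In case (A), gluing
finitely many translated and rotated copies gives a horizontal crossing of
$[0,10hn]\times[0,hn]$. In case (B), a path realizing the event meets any path realizing
its reflection in the line of height $hn/2$, translated horizontally by less than $bn$.
Indeed their endpoints are in opposite orders on the two sides of the strip. Alternating
such copies again gives that horizontal crossing. In both cases, four such crossings
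produce an open circuit around $B_{hn}$ in $B_{10hn}$ with probability tending to $1$.
This contradicts \eqref{arm} for closed paths at $u'$.

\step{3} Fix $M$. We claim that with $\pp_u$-probability tending to $1$, every open path
in $B_{30n}$ of diameter at least $n$ contains $M$ edge-disjoint subpaths of diameter at
least $n/10$.

Let $\e\leq1/10$, with $1/\e$ an integer. By Step 2 and a union bound, with probability
tending to $1$ all open paths in $B_{30n}$ have the following two properties. Their
width and height differ by at most $\e n$. If such a path goes from one side to the
other of a horizontal strip bounded by lines of the grid $\e n\zz^2$, staying in the
strip, then the abscissas of its endpoints differ by at most $\e n$; and likewise for
vertical strips.

Take a path of height at least $n$, say. It contains a crossing of such a strip of
height $(1-\e)n$. Take the lower end of this crossing as the origin, and let $\theta_j$
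be the first time it reaches height $j\e n$. Let $W_j$ be its width up to time
$\theta_j$, and $R_j$ the largest absolute value of its abscissa up to that time. Then
$|W_j-j\e n|\leq\e n$, so $R_{j+1}-R_j\leq W_{j+1}-W_j\leq3\e n$, and the last $R_j$ is
at least $(1-2\e)n/2\geq0.4n$. Thus there are at least $1/(15\e)$ indices $j$ with
$R_{j+1}>R_j\vee0.2n$. At time $\theta_j$ the abscissa is at most $\e n$ in absolute
value. So for these $j$ the piece between $\theta_j$ and $\theta_{j+1}$ has width at
least $n/10$. The claim follows by taking $\e$ small.

\step{4} Let $\phi(n,l)$ be the $\pp_u$-probability that some open path with at most $l$
steps starts in $B_n$ and has diameter $n$. This event depends on $\sigma$ in $B_{2n}$.
A path of diameter $100n$ contains two subpaths of diameter $10n$ at distance at least
$80n$ from each other. Apply Step 3 to both with $M=10^5$, and replace $\sigma$ by
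$\sigma^n$ to obtain independence. We get
\[\phi(100n,10^5l)\leq C_2\,\phi(n,l)^2+o(1),\]
where $C_2$ is absolute and $o(1)$ is uniform in $l$. Take
$\e_1<\e_0\wedge1/(2C_2)$, and $n_1\geq2$ such that $o(1)\leq\e_1/2$ for $n\geq n_1$.
Since $\phi(n_1,1)=0$, we have $\phi(100^jn_1,10^{5j})\leq\e_1$ for all $j$. For $j$
large, $10^{5j}$ exceeds the number of sites of $B_{2\cdot100^jn_1}$, so the constraint
on the number of steps is void. This contradicts \eqref{arm} for open paths.

\step{5} Hence there is a single critical value $u_c(\bt)$. It is continuous in $\bt$
because the two phases are open. Let $A_n$ be the vertical crossing of $[0,n]^2$. By
\eqref{russo} and Proposition \ref{infl}, in a convex neighborhood of a critical
parameter,
\[\|\nabla_\bt\pp[A_n]\|\leq C_3\,\partial_u\pp[A_n]+o(1).\]
So $\pp[A_n]$ decreases by at most $o(1)$ from $(\bt,u)$ to
$(\bt',u+C_3\|\bt'-\bt\|)$. If the first parameter is supercritical, the second is
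therefore not subcritical. Hence $u_c(\bt')\leq u_c(\bt)+C_3\|\bt'-\bt\|$ locally.
\qed

\section{Propagation lemmas}\label{propa}
Here we prove Theorem \ref{static}, together with estimates on propagation that
tolerate sparse defects.

Given an integer $N\geq2$, call a site \emph{big} if an open path joins it to a site at
distance $4N$. Let $\omega^N_{\bt,t}$ be the forest built like $\omega_{\bt,t}$, except
that at the times $t_j$ we remove the big sites. Its state at $x$ depends only on the
seeds in $B_{4kN}(x)$.

\subsection{The critical times}
\begin{proof}[Proof of Theorem \ref{static}-1 and of the properties of $t_c$]
The case $k=0$ is classical. Let $k\geq1$ and assume the result up to $k-1$, so that
$\cH_k$ is open. Let $\bt\in\cH_k$. Let $\omega_j$ be the forest just before the removal
at time $t_j$, and $\cC_j$ its infinite cluster.

\step{1} A finite cluster is surrounded by a closed circuit. So the diameters of the
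finite clusters of $\omega_j$ have exponential tails, locally uniformly in $\bt$. If no
finite cluster of any $\omega_j$ with diameter at least $4N$ meets $B_{4kN+1}(x)$, then
by induction on $j$ the two constructions agree on $B_1(x)$ at all times. Hence
\begin{equation}\label{approx}
\pp\big[\text{the constructions of }\omega_{\bt,\cdot}\text{ and }\omega^N_{\bt,\cdot}
\text{ differ at }x\text{ at some time}\big]\leq Ce^{-cN}.
\end{equation}
Let $\ell_x$ be the largest $j$ such that $x$ belongs to $\cC_j$ or is adjacent to it,
and $\ell_x=0$ if there is none. Let $\xi_x$ record which of the intervals
$(t_{j-1},t_j]$ receive a seed at $x$. Then $\ell$ is a function of $\xi$. It satisfies
\eqref{ql}, by \eqref{approx} with $N$ divided by a constant.

\step{2} We claim that given $\cC_1,\dots,\cC_k$, the sites of $\omega_{\bt,t}$ are
independent and $x$ is open with probability $1-e^{-(t-t_{\ell_x})}$.

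By induction, $\omega_k$ has a product law given $\cC_1,\dots,\cC_{k-1}$. Let $W$ be a
finite set. The event that no site of $W$ is in $\cC_k$ or adjacent to it is determined
by $\omega_k$ outside $W$, and so is $\cC_k$ on this event. Indeed, opening sites of $W$
then merges only finitely many finite clusters. So conditioning further on $\cC_k$ does
not change the law of the sites that are neither in $\cC_k$ nor adjacent to it. The
other sites are vacant after the removal. Adding the seeds of $(t_k,t]$ proves the
claim.

\step{3} We are therefore in the setting of Section \ref{sharp}, with $u=t-t_k$ and
$q_i=1-e^{-(t-t_i)}$. Large values of $u$ are supercritical by Peierls' argument. For
small $u$, choose $n\geq n_0$ such that, with probability greater than $1-\e_0/2$,
$\cC_k$ contains a circuit around $B_n$ in $B_{10n}$. If $u$ is small enough, with
probability greater than $1-\e_0/2$ no seed falls in $B_{10n}$ during $(t_k,t]$. The
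circuit is then vacant at time $t$, and Lemma \ref{fsc} shows that $u$ is subcritical.

Theorem \ref{abstract} gives $t_c=t_k+u_c$, and the local uniformity comes from Lemma
\ref{fsc}. When closed paths decay exponentially, an infinite cluster exists and is
unique, by the usual construction of open crossings and circuits.
\end{proof}

\subsection{Propagation in a supercritical forest}
\begin{proof}[Proof of Theorem \ref{static}-2]
Let $\tilde x$ be the site of the infinite cluster nearest to $x$, with ties broken in a
translation invariant way. Let $d(x,y)$ be the least value of
$\sum_i(w(x_i)+w(x_{i+1}))/2$ over open paths from $\tilde x$ to $\tilde y$. Except with
probability $Ce^{-cn}$, the sites $\tilde0$ and $\tilde e_i$ lie in $B_n$ and are
surrounded by an open circuit in $B_{2n}$, so they are joined in $B_{2n}$. Given the
forest, the marks are i.i.d. exponential variables. So $d(0,e_i)$ has moments of all
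orders, and the shape theorem gives a seminorm $\mu_{\bt,t}$. The marks of the endpoints
contribute $O(\log n)$.

There are at most $4^n$ self-avoiding paths with $n$ steps from a given site, and each
has weight at most $n/20$ with conditional probability at most $(e/20)^n$. Since
$4e<20$, we get $\mu_{\bt,t}\geq\|\cdot\|/20$.
\end{proof}

The norm is non increasing in $t$ because the forest grows with $t$. We now define three
events, for a scale $N$, a norm $\nu$ and $\alpha\in(0,1)$.
\begin{itemize}
\item $\Cir$: there is an open circuit around $B_{3N/2}$ in $B_{2N}\setminus B_{3N/2}$.
\item $\Low(\nu)$: every open path which starts at some $a\in B_N$ and stops at its first
site $a'$ with $|a'-a|=N$ has weight at least $\nu(a'-a)$.
\item $\Up(\nu,\alpha)$: $\Cir$ holds, every point of $[-N,N]^2$ is within distance
$\alpha N$ of a big site, and any two big sites $a,a'\in B_{3N}$ are joined in $B_{20N}$
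by an open path of weight at most $\nu(a'-a)+\alpha N$.
\end{itemize}
They depend on the marked forest in $B_{20N}$ only. For $(\bt,t)\in\cH_{k+1}$ and
$\mu=\mu_{\bt,t}$, both for $\omega_{\bt,t}$ and for $\omega^N_{\bt,t}$,
\begin{equation}\label{good}
\pp\big[\Low((1-\alpha)\mu)\cap\Up(\mu,\alpha)\big]\to1\qquad\text{as }N\to\infty.
\end{equation}
Indeed, with probability tending to $1$ all clusters of diameter at least $\alpha N/4$
that meet $B_{20N}$ are infinite, and Theorem \ref{static}-2 applies. A nearly optimal
path between two sites of $B_{3N}$ stays in $B_{20N}$, because it has weight at most
$12N\mu(e_1)+o(N)$ and leaving costs at least $17N\mu(e_1)-o(N)$. Finally
\eqref{approx} transfers the result to $\omega^N_{\bt,t}$.

\subsection{Propagation among sparse defects}
We call the points $z\in\zz^2$ of the coarse lattice \emph{blocks}. The block $z$ has
the \emph{cell} $Nz+[0,N)^2$, and an event holds \emph{at $z$} if its translate by $Nz$
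holds. If $\Cir$ holds at two $*$-neighboring blocks, their circuits intersect. If it
holds at $z$, every big site in the cell of $z$ is joined to the circuit of $z$.

A finite set of blocks $\cB$ is \emph{$(\alpha,b)$-sparse} if every $*$-connected set
$\Gamma$ contains at most $\alpha|\Gamma|+b$ blocks within distance $1$ of $\cB$.

\begin{lem}\label{peierls}
For all $\alpha>0$ and $D$ there are $\e>0$ and $\delta_n\to0$ with the following
property. Let $\cB\subset B_n$ be random, with independent restrictions to sets at
distance more than $D$, and with $\pp[z\in\cB]\leq\e$ for all $z$. Then $\cB$ is
$(\alpha,\log^2n)$-sparse with probability at least $1-\delta_n$.
\end{lem}
\begin{proof}
A set $\Gamma$ violating the condition meets $B_{n+1}$ and has size $m\geq\log^2n$.
There are at most $Cn^2C^m$ such sets of size $m$. Each violates the condition with
probability at most $2^m(9\e)^{\alpha m/(2D+5)^2}$.
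\end{proof}

The \emph{sea} of $\cB$ is the infinite nearest neighbor component of
$\zz^2\setminus\cB$. The \emph{islands} are the $*$-components of the complement of the
sea. The \emph{coast} of an island is the set of sea blocks that are $*$-neighbors of
it. A coast is connected \cite{ti}, surrounds its island, and lies within distance $1$
of $\cB$. A block belongs to at most four coasts.

Suppose that $\cB$ is $(\alpha,b)$-sparse with $\alpha\leq1/2$. If $W$ is a union of
coasts and $\Gamma\cup W$ is $*$-connected, then
$|W|\leq\alpha(|\Gamma|+|W|)+b$, and so
\begin{equation}\label{coast}
|W|\leq2\alpha|\Gamma|+2b.
\end{equation}
In particular, coasts have at most $2b$ blocks and islands have diameter at most $2b$.

\begin{lem}\label{stab}
There is an absolute constant $C$ such that the following holds for any marked forest.
Let $\cB$ be $(\alpha,b)$-sparse with $\alpha\leq1/2$ and $b\geq1$. Let $V$ be a square.
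Each hypothesis below is required at all sea blocks $z$ with $Nz$ within distance $CbN$
of $V$.
\begin{enumerate}
\item If $\Low(\nu)$ holds, every open path in $V$ from $a$ to $a'$ has weight at least
$(1-C\alpha)\nu(a'-a)-CbN\nu(e_1)$.
\item If $\Cir$ holds, every point of $V$ is surrounded, within distance $CbN$, by an
open circuit made of pieces of the circuits of sea blocks.
\item If $\Up(\nu,\alpha)$ holds and $\nu\geq\|\cdot\|/20$, any two sites $a,a'\in V$ on
circuits of sea blocks are joined by an open path of weight at most
$(1+C\alpha)\nu(a'-a)+CbN\nu(e_1)$, which stays within distance $CbN$ of the segment
$[a,a']$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Cut the path into steps. From a site in a sea cell, follow the path until it has
moved by $N$ in sup norm, or ends; call a complete step of this kind regular. From a
site in an island, jump to the site following the last visit to that island, which is
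in a cell of its coast, or to the end of the path. Let $m$ be the number of regular
steps and $w$ the weight of the path. By $\Low(\nu)$, the total $\nu$-length of the
regular steps is at most $w$, so $mN\nu(e_1)\leq w$.

The starting blocks of the regular steps and the coasts of the islands used form a
$*$-connected set. Each island is used once. By \eqref{coast}, the other steps have
total length at most $CN(\alpha m+b)$. Hence
$\nu(a'-a)\leq(1+C\alpha)w+CbN\nu(e_1)$.

2. No island crosses the annulus of blocks with radii $5b$ and $10b$ around the point.
By duality this annulus contains a circuit of sea blocks. Their open circuits intersect
successively.

3. Let $a$ and $a'$ lie on the circuits of $z$ and $z'$. They are big, since they are
joined to the circuits of a long path of sea blocks. Divide the segment $[Nz,Nz']$ into
$m=|z-z'|$ equal steps. Whenever this sequence of points enters an island, replace it,
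up to its last visit there, by a walk through the points $Nz''$ with $z''$ in the coast.
By \eqref{coast} this creates at most $C(\alpha m+b)$ new steps, each of length at most
$2N$. All the points now lie in sea cells. Choose a big site within distance $\alpha N$
of each point, and join consecutive ones using $\Up(\nu,\alpha)$. Each step costs at
most its $\nu$-length plus $C\alpha N\nu(e_1)$. Since
$mN\nu(e_1)\leq\nu(a'-a)+CN\nu(e_1)$, the result follows.
\end{proof}

\subsection{Propagation in a critical forest}
\begin{lem}\label{crit}
Let $\bt\in\cH_k$ and $t=t_c(\bt)$. For every $l>0$, $\pp[\Low(l\|\cdot\|)]\to1$ as
$N\to\infty$, both for $\omega_{\bt,t}$ and for $\omega^N_{\bt,t}$.
\end{lem}

\begin{proof}
Let $\psi(r,l)$ be the probability that some open path of $\omega_{\bt,t}$ starts in
$B_r$, reaches Euclidean distance $r$ from its starting point, and has weight at most
$lr$. Put $l^*=\sup\{l:\lim_r\psi(r,l)=0\}$. We have $l^*\geq1/20$, as in the proof of
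Theorem \ref{static}-2. By \eqref{approx} it suffices to show that $l^*=\infty$.
Suppose that $l^*<\infty$. Cutting paths into pieces of small macroscopic size shows
that, for fixed $K$ and in probability,
\begin{equation}\label{lstar}
\text{every open path in }B_{Kr}\text{ from }a\text{ to }a'\text{ has weight at least }
l^*\|a'-a\|-o(r).
\end{equation}
By \eqref{approx}, up to an error $o(1)$ we may replace the forest in $B_{Kr}$ by
$\omega_{\bt,t}^{\sqrt r}$, whose range of dependence is $o(r)$.

\step{1} For $n$ large, a rectangle of size $10n\times n$, in any position and
orientation, has an open crossing in its long direction with probability at most
$1-\e_0/4$. Otherwise four copies, obtained by lattice translations and rotations by a
right angle, would give an open circuit around $B_n$ in $B_{10n}$ with probability
greater than $1-\e_0$. This would contradict \eqref{arm}.

\step{2} Let $\alpha$ be small. Consider a path as in the definition of
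$\psi(r,(1+\alpha)l^*)$, stopped when it first reaches distance $r$. By \eqref{lstar},
it stays within distance $C\sqrt\alpha\,r$ of the segment joining its ends. So it
crosses lengthwise one of $C\alpha^{-2}$ fixed rectangles of size
$r/2\times C\sqrt\alpha\,r$. Each of these contains $c/\sqrt\alpha$ well separated
rectangles as in Step 1, all of which must be crossed. Hence
\[\limsup_{r\to\infty}\psi(r,(1+\alpha)l^*)\leq
C\alpha^{-2}(1-\e_0/4)^{c/\sqrt\alpha}.\]
Fix $\alpha$ so that the right side is less than the $\e$ given by Lemma \ref{peierls}
for the values $1/2$ and $D=3$.

\step{3} Fix a large $K$, let $R\to\infty$ and $r=\lfloor R/K\rfloor$. Call $z\in B_{2K}$
fast if the event of Step 2, translated by $2rz$, occurs. With probability at least
$1-\delta_{2K}-o(1)$ the fast set is $(1/2,\log^2(2K))$-sparse.

Take an open path which starts in $B_R$ and reaches Euclidean distance $R$. Cut it into
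successive steps, each stopped on reaching Euclidean distance $r$. There are at least
$K-1$ complete steps. Their starting points lie in boxes $B_r(2rz)$ whose indices form
a $*$-connected set of size at least $K/3$. So at least $K/7$ steps start in a box that
is not fast. With \eqref{lstar}, the weight of the path is at least
$(K-1+\alpha K/7)l^*r-o(r)$, which exceeds $(1+\alpha/10)l^*R$. Hence
\[\limsup_{R\to\infty}\psi(R,(1+\alpha/10)l^*)\leq\delta_{2K}.\]
Letting $K\to\infty$ contradicts the definition of $l^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{static}-3]
Fix $\bt\in\cH_k$, $t\geq t_c(\bt)$ and a small $\alpha$. If $t>t_c(\bt)$, let
$\mathcal G$ be the event in \eqref{good}. If $t=t_c(\bt)$, let
$\mathcal G=\Low(l\|\cdot\|)$ with $l$ arbitrary. Let $(\bt',t')\in\cH_{k+1}$. Declare a
block $z\in B_{2n}$ bad in either of two cases: $\mathcal G$ fails at $z$ in
$\omega^N_{\bt',t'}$; or, just before one of the $k$ removals in this forest, $\Cir$
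fails at a block within distance $30+10k$ of $z$.

The range of dependence, in blocks, does not depend on $N$. For $(\bt',t')=(\bt,t)$ the
probability of being bad tends to $0$ as $N\to\infty$, and for fixed $N$ it is
continuous in $(\bt',t')$. So we can fix $N$ and a neighborhood of $(\bt,t)$ in which the
bad set is $(\alpha,\log^2(2n))$-sparse with probability tending to $1$ as $n\to\infty$.

We claim that, with probability tending to $1$,
$\omega_{\bt',t'}=\omega^N_{\bt',t'}$ on $B_{20N}(Nz)$ for all sea blocks $z\in B_n$.
Such a block belongs to a path $\Gamma\subset B_{2n}$ of sea blocks of diameter at least
$n$. Let $W_j$ be the set of sites within distance $(20+10(k-j))N$ of $N\Gamma$. Suppose
that the two forests agree on $W_{j-1}$ before the $j$-th removal. The block of a site
$x\in W_j$ belongs to a translate of $\Gamma$ along which $\Cir$ holds, with circuits
contained in $W_{j-1}$. These circuits lie in a cluster of diameter at least $n$. With
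probability tending to $1$, all such clusters meeting $B_{3nN}$ are infinite. So $x$ is
big if and only if it is in the infinite cluster, and the forests agree on $W_j$ after
the removal. This proves the claim.

Now apply Lemma \ref{stab} to $\omega_{\bt',t'}$ in $V=[-n,n]^2$, let $n\to\infty$, and
compare with Theorem \ref{static}-2. In the first case we get
$(1-C\alpha)\mu_{\bt,t}\leq\mu_{\bt',t'}\leq(1+C\alpha)\mu_{\bt,t}$. In the second case
we get $\mu_{\bt',t'}\geq(1-C\alpha)l\|\cdot\|$.
\end{proof}

\section{Existence and uniqueness of the limit process}\label{limit}
We first apply Definition \ref{lffp} to a finite set of matches. If there is no source
for $T_{k+1}$, we set $T_j=\infty$ for all $j>k$. Admissible paths have Euclidean speed
at most $20$.

\begin{lem}\label{gen}
Suppose that $\bT_k:\rr^2\to\cH_k$ is locally Lipschitz, and that the set of sources for
$T_{k+1}$ is finite and nonempty.
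\begin{enumerate}
\item $T_{k+1}$ is finite and locally Lipschitz, $T_{k+1}>S_k$, and the sets
$\{T_{k+1}\leq M\}$ are compact.
\item Let $x'$ be a point which is not the position of a source, and let $\alpha>0$. For
all small $r$ there is $x$ with $\|x-x'\|=r$ and
\[T_{k+1}(x')-T_{k+1}(x)\geq(1-\alpha)F_k(x',T_{k+1}(x'),x'-x).\]
\end{enumerate}
\end{lem}

\begin{proof}
1. One may wait at a source as long as needed and then move slowly along a segment, so
$T_{k+1}$ is finite. The bound on the speed shows that the sets $\{T_{k+1}\leq M\}$ are
bounded.

Let $K$ be a compact set and $\Lambda$ a Lipschitz constant of $S_k$ on $K$. By Theorem
\ref{static}-3 there is $g>0$ such that $F_k(x,t,v)\geq2\Lambda\|v\|$ whenever $x\in K$
and $S_k(x)<t\leq S_k(x)+g$. Along an admissible path in $K$, the function
$u-S_k(\gamma(u))$ thus has derivative at least $1/2$ almost everywhere that it is below
$g$. It therefore stays above the minimum of $g$ and its initial value. So
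$T_{k+1}-S_k$ is locally bounded below by a positive constant.

Consequently, from any point reached by an admissible path one can continue a short way
in any direction, at a speed which is locally bounded below. Hence $T_{k+1}$ is locally
Lipschitz.

2. Take a nearly optimal path to $x'$, and let $(x,u)$ be its last point with
$\|x-x'\|=r$. Then $u\geq T_{k+1}(x)\geq T_{k+1}(x')-Cr$. By continuity of $F_k$, for
$r$ small the rest of the path lasts at least $(1-\alpha)F_k(x',T_{k+1}(x'),x'-x)$.
Conclude by compactness of the circle.
\end{proof}

By induction, the recursion is well defined for a finite set of matches. We say that a
match $(y,s)$ is of \emph{generation} $k+1$ if $T_k(y)<s\leq T_{k+1}(y)$. A source for
$T_{k+1}$ with $s>T_{k+1}(y)$ is reached by a path from an earlier source, so it can be
ignored. From now on, \emph{source} means a source for $T_{k+1}$ of generation $k+1$;
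it satisfies $s=T_{k+1}(y)$. Each finite $T_{k+1}$ has at least one source. So with $m$
matches, $T_{m+1}=\infty$.

\begin{proof}[Proof of Theorem \ref{wp}]
\step{1} Suppose that two sets of matches agree in the cone with apex $(x,t)$. We claim
that they give the same $T_k(x')\wedge t'$ for all $k$ and all $(x',t')$ in this cone.
Indeed, an admissible path for $T_{k+1}$ ending in the cone stays in the cone, and
$T_k(\gamma(u))<u$ along it. By induction on $k$, the histories $\bT_k(\gamma(u))$ are
the same for both sets, and so are the admissibility of the path and the status of the
match it starts from.

This argument applies to the infinite set of matches for as long as the recursion is
defined. So wherever $T_{k+1}$ is finite, it coincides locally with the function built
from finitely many matches, and Lemma \ref{gen} applies. Moreover $T_k(x)\geq t$ as soon
as $k$ exceeds the number of matches in the cone.

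\step{2} It remains to see that $T_{k+1}$ is finite everywhere if $T_k$ is. Let $V$ be a
disc and $t$ an integer. The event $\{\sup_VT_k<t\}$, and the function $\bT_k$ on $V$ on
this event, are determined by the matches before time $t$. Consider the matches falling
in $V$ after time $t\vee(\sup_VS_k+1)$. They hit the infinite cluster independently,
with a probability which is positive and non decreasing in time. So a.s. one of them
does, and slow segments from it reach every point of $V$.

\step{3} Fix $k\geq1$ and $t$. The gradient of a locally Lipschitz function vanishes
almost everywhere on a level set. By Lemma \ref{gen}-2, $\nabla T_k\neq0$ almost
everywhere. So $\{T_k=t\}$ has Lebesgue measure zero, and $\pp[T_k(x)=t]=0$ by
translation invariance.
\end{proof}

We also record that for the Poisson process restricted to a bounded set, a.s. no match
$(y,s)$ satisfies $s=S_k(y)$ for some $k$. Indeed, by Step 1, this equality would also
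hold for the process built without that match. For a given configuration of the other
matches and a given $y$, it holds for finitely many $s$ only, and we conclude by the
Mecke formula.

\section{Localization of the $(\la,\pi)$-FFP}\label{loc}
\begin{lem}\label{local}
Let $T>0$ and $A>24T$. Remove all the matches outside $B_{A\pi}$. With probability
tending to $1$ as $\pi\to\infty$, this does not change the $(\la,\pi)$-FFP in
$B_{A\pi/2}$ up to time $T$.
\end{lem}
\begin{proof}
In $B_{A\pi}$, a first discrepancy at a site can only appear at a jump of $N^P$ at a
neighbor which already has one. A discrepancy in $B_{A\pi/2}$ therefore requires a
self-avoiding path with $n=\lfloor A\pi/2\rfloor$ steps, starting next to the boundary
of $B_{A\pi}$, along which the processes $N^P$ jump in order before time $T$. This has
probability at most $CA\pi\,4^n(\pi T)^n/n!$, which tends to $0$.
\end{proof}

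The discrete matches are the images under $(y,s)\mapsto(\lfloor\pi y\rfloor,s)$ of a
Poisson process with intensity $\la\pi^2$. In a bounded set, this process can be coupled
to agree with the limit matches with probability tending to $1$.

By Lemma \ref{local} and Theorem \ref{wp}, we may thus keep only the matches in
$[-A,A]^2\times[0,A]$, for a large $A$, in both processes. We then condition on their
positions and times. By dominated convergence, it suffices to prove Theorem
\ref{converge} and Corollary \ref{cor} for a fixed finite set of matches $(y_i,s_i)$,
$i\leq m$. We may assume that the points $y_i$ and $x_j$ are all distinct, and that
a.s. $s_i\neq S_k(y_i)$ and $t_j\neq T_k(x_j)$ for all $i,j,k$.

\section{Convergence in the regime $\cR(\kappa)$}\label{conv}
\subsection{The coupling}
Each point $y$ among the $y_i$ and the $x_j$ has its own seeds $\Xi^y$. In the discrete
process we use the translate of $\Xi^y$ on $B_{\log\pi}(\lfloor\pi y\rfloor)$, and one
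further independent copy of $\Xi$ on all other sites. The match $i$ falls on
$\lfloor\pi y_i\rfloor$ at time $s_i$. A tree with mark $w$, once ignited, burns for a
time $w/\pi$. A tree burns at most once and its mark has no effect before that, so this
construction gives the law of the FFP with the prescribed matches.

The functions $T_k$ are determined by the lists of sources of the successive
generations, and there are finitely many possible lists. We fix one of them, so that
the $T_k$ are deterministic from now on. A statement holds \emph{w.h.p.} if the
probability that this list occurs and the statement fails tends to $0$ as
$\pi\to\infty$.

Let $\eta^k$ be the discrete process in which only the matches of generation at most $k$
fall. For a site $x$ and a block $z$, we write $\bar x=x/\pi$ and $\hat z=Nz/\pi$. We
put $b=\log^3\pi$ and $\rho=\log^4\pi$. A site is \emph{large} if its cluster has
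diameter at least $\rho$. For fixed $N$, $\rho$ is much larger than $bN$.

\subsection{A favorable event}
For any fixed $T$ and $C$, the following two properties hold w.h.p.
\begin{itemize}
\item[(F1)] Up to time $T$, in all the processes $\eta^k$, nothing burns at distance
more than $12T^2\pi+1$ from the matches.
\item[(F2)] Up to time $T$, each site of $B_{C\pi}$ receives at most $\log^2\pi$ seeds,
and their marks are at most $\log^2\pi$.
\end{itemize}
The second is immediate. For the first, a fire going further would use
$n=\lceil12T^2\pi\rceil$ distinct seeds on successive neighboring sites, starting from
a match, with total mark at most $\pi T$. The mean number of such sequences is at most
$m(4T)^n(\pi T)^n/n!$, which tends to $0$.

Given $N$, a \emph{$(D,\e)$-defect set of order $k$} is a set of blocks
$\cB=\cB'\cup\cB''$, depending on $\pi$, of the following form. The set $\cB'$ is
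contained in $B_{C\pi}$ for some $C$. The event $\{z\in\cB'\}$ depends only on the marked
seeds in $B_{DN}(Nz)$ and has probability at most $\e$. The set $\cB''$ consists of the
blocks $z$ with $Nz$ within distance $2\log\pi$ of a match of generation at most $k$.

By Lemma \ref{peierls}, if $\e$ is small enough in terms of $\alpha$ and $D$, such a set
is w.h.p. $(\alpha,b)$-sparse. Adding blocks to $\cB$ can only shrink the sea.

\subsection{Heart of the proof}
\begin{prop}\label{heart}
For each $k$ with $T_k<\infty$, the following holds.
\begin{itemize}
\item[(a)] For all $T,\e>0$, w.h.p. no site $x$ is burning in $\eta^k$ at a time in
$[T_k(\bar x)+\e,T]$.
\item[(b)] For each $R$ there is $D$ with the following property. For all $T,\e>0$, all
compact $K\subset\rr^2$ and all large enough $N$, there is a $(D,\e)$-defect set of
order $k$ such that w.h.p., for all sea blocks $z$ with $\hat z\in K$ and all
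$t\in[T_k(\hat z)+\e,T]$,
\[\eta^k_t=\omega^N_{\bT_k(\hat z),t}\quad\text{on }B_{RN}(Nz),
\text{ marks included.}\]
\end{itemize}
\end{prop}

This is trivial for $k=0$. We assume it for some $k$, and we write $\zeta=\eta^k$ and
$\eta=\eta^{k+1}$. By (a), the forest $\zeta$ only grows after time $T_k+\e$. We prove
four lemmas and then the proposition for $k+1$.

\begin{lem}\label{point}
Let $y$ be one of the $x_j$ or the position of a match of generation greater than $k$,
and let $s>T_k(y)$. For each $r$, w.h.p.
$\zeta_s(\lfloor\pi y\rfloor+\cdot)=\omega_{\bT_k(y),s}(\Xi^y)$ on $B_r$. If
$s>S_k(y)$, then w.h.p. $\lfloor\pi y\rfloor$ is large in $\zeta_s$ whenever the origin
is in the infinite cluster of this forest.
\end{lem}

\begin{proof}
Apply (b) with $R=10$, $\e$ small and $N$ large. If $s>S_k(y)$, add to $\cB'$ the blocks
$z$, with $\hat z$ in a small neighborhood of $y$, at which $\Cir$ fails in
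$\omega^N_{\bT_k(\hat z),s}$.

Let $z$ be the block of $\lfloor\pi y\rfloor$, and suppose that it is in an island.
W.h.p. the coast has at most $2b$ blocks, so it is far from $\cB''$. It is then a
connected set surrounding $z$ and lying within distance $1$ of $\cB'$. The count in the
proof of Lemma \ref{peierls} shows that this has small probability when $\e$ is small
and $N$ is large.

If $z$ is in the sea, then w.h.p. $\zeta_s=\omega^N_{\bT_k(y),s}$ on $B_{10N}(Nz)$,
because $\bT_k(\hat z)\to\bT_k(y)$. By \eqref{approx}, this agrees there with the
translate of $\omega_{\bT_k(y),s}(\Xi^y)$, except with probability $Ce^{-cN}$. If the
origin is in the infinite cluster, the site $\lfloor\pi y\rfloor$ is big. It is then
joined to the circuits of a path of sea blocks of macroscopic length, so it is large.
All the error probabilities are arbitrarily small.
\end{proof}

For a match $i$ of generation $k+1$ which is not a source, let $X_i$ be the cluster of
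$\lfloor\pi y_i\rfloor$ in $\zeta_{s_i}$, possibly empty. Since $s_i\neq S_k(y_i)$, the
corresponding cluster of the limit forest is finite. By Lemma \ref{point}, w.h.p. $X_i$
has diameter at most $\log\pi$, and no seed falls on it or next to it during
$[s_i,s_i+\pi^{-1/2}]$. Let $X$ be the union of the $X_i$, and let $\zeta^\circ$ be
$\zeta$ with the sites of $X$ made vacant.

\begin{lem}\label{LU}
Let $t_0>S_k(x_0)$, $F=F_k(x_0,t_0,\cdot)$ and $\alpha>0$. For $h>0$ small and
$V=x_0+[-h,h]^2$, w.h.p. the following holds in $\zeta^\circ_t$ for all
$t\in[t_0-h,t_0+h]$.
\begin{itemize}
\item[(L)] Every open path in $\pi V$ from $a$ to $a'$ has weight at least
$(1-\alpha)F(a'-a)-\sqrt\pi$.
\item[(U)] Every point of $\pi V$ is within distance $\rho$ of a large site. Any two
large sites $a,a'\in\pi V$ are joined by an open path which stays within distance $\rho$
of $[a,a']$ and has weight at most $(1+\alpha)F(a'-a)+\sqrt\pi$.
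\end{itemize}
\end{lem}

\begin{proof}
Let $\alpha'$ be small compared with $\alpha$. Take a defect set from (b) with $R=20$,
and add the blocks $z$ with $Nz$ within distance $2\log\pi$ of a match of generation
$k+1$ that is not a source. Add also the blocks $z$, with $|\hat z-x_0|\leq3h$, such
that
\begin{itemize}
\item $\Low((1-\alpha')F)\cap\Up(F,\alpha')$ fails at $z$ in
$\omega^N_{\bT_k(x_0),t_0}$, or
\item a seed falls in $B_{(20+4k)N}(Nz)$ within time $h'$ of one of the times
$T_1(x_0),\dots,T_k(x_0),t_0$.
\end{itemize}
The range of dependence does not depend on $N$. Choose $\e$ small, then $N$ large using
\eqref{good}, then $h'$ small, so that the whole set is w.h.p. $(\alpha',b)$-sparse.
Finally choose $h\leq h'$ such that $|T_j(x)-T_j(x_0)|<h'$ for $j\leq k$ and
$|x-x_0|\leq3h$.

At every sea block $z$ of this region, $\zeta^\circ_t=\omega^N_{\bT_k(x_0),t_0}$ on
$B_{20N}(Nz)$ for all $t\in[t_0-h,t_0+h]$. So Lemma \ref{stab} applies, and its first
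point gives (L). The sites on the circuits of sea blocks are large. By the second point
and (F2), every large site is joined to such a circuit within distance $CbN$, by a path
of weight at most $Cb^2N^2\log^2\pi$. The third point then gives (U).
\end{proof}

In the next two proofs we use the following remark. To show that a statement holds
w.h.p., it suffices to show that every sequence $\pi\to\infty$ has a subsequence along
which a.s. it holds eventually. By diagonal extraction and the Borel--Cantelli lemma, we
may assume that countably many statements already proved hold eventually. For each
$\alpha=1/j$, countably many boxes from Lemma \ref{LU} with $h\leq1/j$ cover
$\{t>S_k(x)\}$. Since $F_k$ is continuous, we may therefore use (L) and (U)
simultaneously for all $(x_0,t_0)$ and all $\alpha$.

Let $\tau(x)$ be the first time at which $\eta$ and $\zeta$ differ at $x$, marks
included. We first show that the new fire is not early.

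\begin{lem}\label{early}
For all $T,\e>0$, w.h.p. the following holds for every $x$ with $\tau(x)\leq T$. At time
$\tau(x)$, a tree standing in $\zeta$ is ignited in $\eta$, and $\zeta$ does not burn at
$x$ between $\tau(x)$ and $T$. If $x\notin X$, then
$\tau(x)\geq T_{k+1}(\bar x)-\e$. Moreover, the fire lit by a match $i$ of generation
$k+1$ which is not a source stays in $X_i$ and is out by time $s_i+\pi^{-1/2}$.
\end{lem}

\begin{proof}
By (F1), nothing burns before time $T$ outside $\pi K$, for some square $K$. We may
assume that $T_{k+1}-3\e>S_k$ on $K$. Choose $\e_1>0$ such that $S_k\geq T_k+2\e_1$ on
$K$, and $s_i\geq T_k(y_i)+2\e_1$ for the matches of generation $k+1$. By (a), $\zeta$
does not burn at $x$ after $T_k(\bar x)+\e_1$. Call $x\notin X$ a \emph{violation} if
$\tau(x)<T_{k+1}(\bar x)-\e$.

\step{1} We go through the times $\tau(x)\leq T$ in increasing order, up to and
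including the first violation. A first discrepancy at $x$ is caused by a match of
generation $k+1$, or by a neighbor which already has a discrepancy. Inductively, it
occurs after time $T_k(\bar x)+2\e_1-o(1)$, when $\zeta$ no longer burns at $x$ or next
to it. So it is the ignition in $\eta$ of a tree of $\zeta$.

In particular the neighbors of $X_i$, which are vacant in $\zeta$ until
$s_i+\pi^{-1/2}$, are also vacant in $\eta$ from time $s_i$ until then. By (F2), the
fire of the match $i$ dies in $X_i$ during this time.

\step{2} Let $x\notin X$ be one of the sites considered. If it is not ignited by a
source, it is ignited by a neighbor $x'$. If $x'\notin X$, this happens no earlier than
the end of the burning of $x'$ that starts at $\tau(x')$. Hence
$\tau(x)\geq\tau(x')+w(x')/\pi$, where $w(x')$ is the mark of the tree of $\zeta$. If
$x'\in X_i$, then by Step 1 the fire entered $X_i$ from a neighbor $x''\notin X$, with
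$\tau(x'')<\tau(x)$.

Going backwards, we get a chain $z_0,\dots,z_n=x$ of sites outside $X$, with increasing
$\tau$, which starts at a source. It consists of nearest neighbor steps as above and of
jumps over the sets $X_i$. After shortcuts, there are at most $m$ jumps, each of length
at most $\log\pi+2$. If there is no source, there is no such chain and the lemma is
proved.

\step{3} Suppose that there is a violation for infinitely many $\pi$. For the chain
leading to the first violation, put $\gamma^\pi(u)=\bar z_l$ for
$u\in[\tau(z_l),\tau(z_{l+1}))$, and $\gamma^\pi(\tau(z_n))=\bar z_n$. The graph of
$\gamma^\pi$ lies in the compact set
\[\{(x,t):x\in K,\ T_{k+1}(x)-2\e\leq t\leq T\}\subset\{t>S_k(x)\}.\]
Suppose that between times $u$ and $u'$ it stays in a box of Lemma \ref{LU}. The sites
visited are open in $\zeta^\circ_{t_0+h}$, with the same marks. So (L) gives
\[(1-\alpha)F_k(x_0,t_0,\gamma^\pi(u')-\gamma^\pi(u))\leq u'-u+o(1).\]
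Using a finite cover, we see that the $\gamma^\pi$ are Lipschitz up to an error $o(1)$.
A subsequence therefore converges uniformly to a Lipschitz path $\gamma$ starting at a
source. Letting $\alpha\to0$ in the last inequality shows that $\gamma$ is admissible.
But $\gamma$ ends at a point $(x,t)$ with $t\leq T_{k+1}(x)-\e$. This contradicts the
definition of $T_{k+1}$.
\end{proof}

Assume now that $T_{k+1}<\infty$. Let $G_\e$ be the set of sites $x$ which are large in
$\zeta^\circ$ at time $T_{k+1}(\bar x)-\e$. We show that the fire is not late.

\begin{lem}\label{late}
Let $K$ be compact, and let $\e>0$ be such that $T_{k+1}-\e>S_k$ on $K$. W.h.p. every
$x\in G_\e\cap\pi K$ satisfies $\tau(x)\leq T_{k+1}(\bar x)+\e$.
\end{lem}

\begin{proof}
Decreasing $\e$ strengthens the statement, so we may take $\e$ as small as we like and
$K=\{T_{k+1}\leq M\}$, with $M$ so large that $K$ contains the sources. Let $T=M+2$. We
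argue along a subsequence, as explained above.

\step{1} Let $(y_i,s_i)$ be a source. The origin belongs to the infinite cluster of
$\omega_{\bT_k(y_i),s_i}(\Xi^{y_i})$. It is joined by a finite path to the infinite
cluster at any earlier supercritical time. So a.s. it is already in the infinite cluster
at some rational time in $(S_k(y_i),s_i)$. By Lemma \ref{point}, for $\e$ small,
$\lfloor\pi y_i\rfloor\in G_\e$ eventually. Moreover
$\tau(\lfloor\pi y_i\rfloor)\leq s_i$.

\step{2} Let $x_0\in K$, $t_0=T_{k+1}(x_0)$ and $\alpha>0$. Take $h$ from Lemma \ref{LU}
and put $t=t_0-(\e\wedge h)/2$. Let $a,a'\in G_\e$, with $\bar a,\bar a'$ in a small
enough neighborhood of $x_0$. Both sites are large in $\zeta^\circ_t$, so (U) gives a
path between them which is open at time $t$. By Lemma \ref{early}, $\tau>t$ on all of
this path. Hence, when a site of the path finishes its first burning after time $t$, the
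next site has either been ignited already or is ignited at that moment. It follows that
\begin{equation}\label{sub}
\tau(a')\wedge T\leq\tau(a)\wedge T+(1+\alpha)F_k(x_0,t_0,\bar a'-\bar a)+o(1).
\end{equation}
By (U), $G_\e/\pi$ becomes dense in a neighborhood of $K$. So from any subsequence we
can extract a further one along which $\tau\wedge T$, restricted to $G_\e$, converges
uniformly near $K$ to a continuous function $\bar\tau$. This function satisfies
\eqref{sub} without the error term. By Step 1, $\bar\tau\leq T_{k+1}$ at the sources.

\step{3} Let $\delta>0$, and let $x'$ be a maximum point of
$\bar\tau-(1+\delta)T_{k+1}$ on $K$. Suppose that $x'$ is not the position of a source.
Choose $\alpha$ with $1+\alpha<(1+\delta)(1-\alpha)$. Lemma \ref{gen}-2 gives a point
$x\in K$, as close to $x'$ as we wish, for which \eqref{sub} yields
\[\bar\tau(x')-\bar\tau(x)\leq(1+\alpha)F_k(x',T_{k+1}(x'),x'-x)
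<(1+\delta)\big(T_{k+1}(x')-T_{k+1}(x)\big).\]
This contradicts maximality. So the maximum is attained at a source, and it is at most
$0$. Letting $\delta\to0$ gives $\bar\tau\leq T_{k+1}<T$ on $K$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heart} for $k+1$]
We may assume that $R\geq2$ and, by (F1), that $K$ is a square such that nothing burns
outside $\pi K$ before time $T$. Let $K'$ be a compact neighborhood of $K$.

\step{1} Take a defect set of order $k$ from (b), with radius $R+10$, on $K'$, with a
horizon beyond $\max_{K'}T_{k+1}+1$ and a very small $\e$. Add the neighborhoods of the
matches of generation $k+1$. Add also the blocks $z$ with $\hat z\in K'$ such that
\begin{itemize}
\item in $\omega^N_{\bT_k(\hat z),T_{k+1}(\hat z)}$, $\Cir$ fails at a block within
distance $R+1$ of $z$, or
\item a seed falls in $B_{(R+10)N}(Nz)$ during the window
$T_{k+1}(\hat z)+[-5\e',5\e']$.
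\end{itemize}
The parameters $(\bT_k(x),T_{k+1}(x))$, $x\in K'$, form a compact subset of $\cH_{k+1}$.
So the first event has uniformly small probability for $N$ large. The second has small
probability for $\e'$ small, chosen after $N$. We obtain a defect set of order $k+1$,
with probability as small as we wish and with range depending only on $R$ and $k$.

\step{2} Let $z$ be a sea block with $\hat z$ in or near $K$. During the window, $\zeta$
is constant on $B_{(R+10)N}(Nz)$ and equal to
$\omega^N_{\bT_k(\hat z),T_{k+1}(\hat z)}$. Let $x\in B_{RN}(Nz)$ be a tree of this
forest.

If $x$ is big, it is joined to the circuit of its cell, hence to that of $z$, hence to
the circuits of a long path of sea blocks. So $x\in G_{\e'}$. By Lemmas \ref{early} and
\ref{late}, $x$ is ignited within time $\e'$ of $T_{k+1}(\bar x)$. By (F2) it is vacant
from time $T_{k+1}(\hat z)+2\e'$ to the end of the window.

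If $x$ is not big, its cluster contains no match and is surrounded by sites that are
vacant in $\zeta$ throughout the window. By Lemma \ref{early} these sites are not
ignited, so no discrepancy reaches $x$ before the end of the window. Therefore
\begin{equation}\label{after}
\eta_t=\omega^N_{\bT_{k+1}(\hat z),t}\quad\text{on }B_{RN}(Nz),\qquad
\text{for }t\in T_{k+1}(\hat z)+[2\e',5\e'].
\end{equation}

\step{3} We show that no fire survives behind the front. Let $x\in\pi K$. By Lemma
\ref{stab}-2 and Step 2, $x$ is surrounded within distance $\rho$ by a circuit which is
vacant in $\eta$ during $T_{k+1}(\bar x)+[2.5\e',4.5\e']$. No match falls inside the
circuit during this period, because the matches of $\eta$ satisfy
$s_i\leq T_{k+1}(y_i)$. By (F2), at most $C\rho^2\log^2\pi$ trees are available inside,
and each burns for at most $\log^2\pi/\pi$. So any fire inside is out after a time
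$o(1)$. Hence $x$ does not burn during $T_{k+1}(\bar x)+[3\e',4\e']$.

Every burning site is linked to a match by a chain of transmissions. Along this chain,
$t-T_{k+1}(\bar x)$ starts below $o(1)$, increases continuously while a tree burns, and
changes by $o(1)$ at each transmission. So it never reaches $3\e'$. This proves (a).
After time $T_{k+1}+3\e'$, both sides of \eqref{after} only grow, with the same seeds.
This proves (b).
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{converge}]
The full discrete process is $\eta^{k+1}$, where $k$ is the last index with
$T_k<\infty$. Note that Lemma \ref{early} also holds for this last $k$.

1. Consider the passage from $\eta^k$ to $\eta^{k+1}$, for any $k$. By Lemma
\ref{early}, everything that burns in $\eta^k$ still burns in $\eta^{k+1}$. By the same
lemma and Proposition \ref{heart}-(a), the new burning points are of two kinds. Those of
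the first kind lie within $2\e$ in time of the graph of $T_{k+1}$. Those of the second
kind come from a match $i$ that is not a source and has $X_i\neq\emptyset$, and they lie
within $o(1)$ of $(y_i,s_i)$. By Lemma \ref{point}, w.h.p. $X_i\neq\emptyset$ exactly
when this match hits a tree in the limit process.

Conversely, by (U) and Lemmas \ref{early} and \ref{late}, every point of the graph of
$T_{k+1}$ is close to a burning point. A match which hits a tree either lies on this
graph or, by Lemma \ref{early}, ignites that tree in the discrete process. This proves
point 1.

2. Let $T_k(x_j)<t_j<T_{k+1}(x_j)$. By Lemma \ref{early}, applied to each later
generation, w.h.p. the full process agrees with $\eta^k$ in a macroscopic neighborhood
of $(x_j,t_j)$. Lemma \ref{point} concludes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Exclude the countably many atoms of the laws of the variables $S_k(0)$. Then a.s.
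$t\neq t_c(\bT(0,t))$. Apply the coupling with $q=1$, $x_1=0$ and $t_1=t$. On
$\{\Delta_t<\infty\}$, Theorem \ref{converge}-2 shows that w.h.p.
$\Delta^{\la,\pi}_t=\Delta_t$.

On $\{\Delta_t=\infty\}$ we have $S_k(0)<t<T_{k+1}(0)$ for some $k$. By Lemma
\ref{point}, w.h.p. the origin is large in $\eta^k_t$. By (U), it is joined to a site at
distance at least $h\pi/2$, where $h>0$ depends only on the limit process. If $h$ is
small, the full process agrees with $\eta^k$ in that region, as above. So w.h.p.
$\Delta^{\la,\pi}_t\geq h\pi/2$. Both assertions follow by dominated convergence.
\end{proof}

\end{document}
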